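\documentclass[a4paper,11pt,reqno]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,dsfont,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vep}{\varepsilon}
\newcommand{\1}{\mathds 1}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

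\title{The pressure of the two dimensional dilute Fermi gas\\ to all orders and at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study spin-$\frac12$ fermions in the plane with a repulsive interaction of finite range and scattering length $\fa$. Hard discs are included. We prove that the pressure at temperature $T$ and chemical potential $\mu$ has an asymptotic expansion to all orders in $\delta=2/|\log(\fa^2\max\{T,\mu\})|$, with remainder bounds that are uniform in the temperature. We compute the second order term and deduce the Fermi liquid law with effective mass $m^*/m=1+\delta^2/2$ in a range of low temperatures. We also show, for fermions and for bosons, that the pressure depends on the potential only through $\fa$, up to a power of the gas parameter.
\end{abstract}

\section{Introduction}
The dilute Fermi gas is the standard microscopic example of Landau's theory of Fermi liquids. Its interaction may be arbitrarily strong, but collisions are rare, and the equation of state is expected to have an expansion in which the potential is represented by its scattering length $\fa$. In two dimensions the expansion parameter is an inverse logarithm. There are therefore infinitely many terms that are larger than any power of the gas parameter.

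At $T=0$ the first of these terms go back to Bloom \cite{Bloom} and to Engelbrecht, Randeria and Zhang \cite{ERZ}; see \cite{BBFM} for a recent account. For the unpolarized gas of density $\rho$ the predicted energy density is
\begin{equation}\label{eq:ERZ}
e(\rho)=\pi\rho^2\Big(1+x+\big(\tfrac34-\log2\big)x^2+\dots\Big),\qquad x=\big|\log\big(\tfrac12e^{\gamma_{\rm E}}\fa\sqrt{2\pi\rho}\big)\big|^{-1},
\end{equation}
where $\gamma_{\rm E}$ is Euler's constant. The term of order $x$ was proved by Lieb, Seiringer and Solovej \cite{LSS}. A second order upper bound was recently obtained by Hainzl, Saxler and Seiringer \cite{HSS}. At low positive temperature the same theory predicts that the thermal part of the pressure is that of an ideal gas with a larger mass,
\begin{equation}\label{eq:Landau}
p(T,\mu)-p(0,\mu)\approx\frac{m^*}{m}\,\frac{\pi T^2}{12},\qquad \frac{m^*}{m}=1+\frac{x^2}2+\dots .
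\end{equation}

Rigorous results at $T>0$ are of two kinds. The first concerns dilute gases in three dimensions. Seiringer \cite{Sei} derived the first correction to the pressure, and Chen, Wu and Zhang \cite{CWZ} proved a positive temperature version of the Huang--Yang formula, whose ground state version is due to Giacomelli, Hainzl, Nam and Seiringer \cite{GHNS}. The second kind consists of convergent expansions for two-dimensional Fermi liquids \cite{FMRT,DR,BGM}. These require a weak interaction and an ultraviolet cutoff, and they do not apply to a fixed potential at low density. For the latter problem in two dimensions we know of no earlier result beyond first order at $T>0$.

We prove that the pressure has an expansion to all orders, uniformly in the temperature, and we derive \eqref{eq:Landau} from it. Our starting point is an idea from the upper bound of Haberberger and Junge \cite{HJ} for the two-dimensional Bose gas. In a box of moderate size a Jastrow factor of very short range changes the potential, as in \cite{FGJMO}, while it hardly moves a thermal state in trace norm. A Fannes type inequality then controls the entropy. We apply this idea to the exact Gibbs state instead of an explicit one. This gives a comparison between potentials that works in both directions and whose error is smaller than every power of the logarithm.

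\subsection{Setting and Main Result}
By a potential of range $R$ we mean a measurable radial function $v:\R^2\to[0,\infty]$ that vanishes for $|x|>R$ and has scattering length $\fa>0$, see Section~\ref{sec:scat}. On the Fock space of spin-$\frac12$ fermions in a square of side $L$ let
\begin{equation}
\cH_v=\bigoplus_{N\ge0}\Big(\sum_{i=1}^N-\Delta_i+\sum_{i<j}v(x_i-x_j)\Big),
\end{equation}
defined through its quadratic form, and let $\cN$ be the number operator. The pressure is
\begin{equation}
p_v(T,\mu)=\lim_{L\to\infty}\frac T{L^2}\log\tr e^{-(\cH_v-\mu\cN)/T},
\end{equation}
with Dirichlet boundary conditions. At $T=0$ it is defined by continuity. We write $\beta=1/T$ and
$$
\cP=\{(T,\mu):\ T\ge0,\ \max\{T,\mu\}=1\}.
$$

\begin{theorem}\label{thm:main}
There are constants $c,C,\kappa>0$, constants $C_n$ and bounded functions $c_0,c_1,\dots$ on $\cP$ with the following property. Let $T\ge0$ and $\mu\in\R$ with $E:=\max\{T,\mu\}>0$, and let $v$ be a potential of range $R$ with $ER^2\le c$. Then for every $n$
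\begin{equation}\label{eq:main}
\Big|\frac{p_v(T,\mu)}{E^2}-\sum_{k=0}^nc_k\Big(\frac TE,\frac\mu E\Big)\delta^k\Big|\le C_n\delta^{n+1}+C(ER^2)^\kappa,\qquad\delta=\frac2{|\log(E\fa^2)|}.
\end{equation}
For $(T,\mu)\in\cP$ with $T>0$ put $n_k=(1+e^{\beta(k^2-\mu)})^{-1}$ and $\varrho=(2\pi)^{-2}\int n_k\,\dd k$. Then $c_0$ is the pressure of the ideal gas, $c_1=-4\pi\varrho^2$, and
\begin{equation}\label{eq:c2}
\begin{split}
c_2=16\pi^2\varrho^2\partial_\mu\varrho&-4\pi\int n_kn_{k'}\log\frac{e^{\gamma_{\rm E}}|k-k'|}4\,\frac{\dd k\,\dd k'}{(2\pi)^4}\\
&-16\pi^2\,\pv\!\int\frac{n_kn_{k'}n_q}{(q-k)\cdot(q-k')}\,\frac{\dd k\,\dd k'\,\dd q}{(2\pi)^6}.
\end{split}
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:mass}
Fix $v$ and $0<\vep<\frac12$. As $\mu\downarrow0$ we have, uniformly for $\delta^{1-\vep}\le T/\mu\le\delta^{\vep}$,
$$
p_v(T,\mu)-p_v(0,\mu)=\frac{\pi T^2}{12}\Big(1+\frac{\delta^2}2+o(\delta^2)\Big).
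$$
\end{corollary}

The comparison between potentials does not use the Pauli principle, so we state it for spinless bosons as well.

\begin{theorem}\label{thm:univ}
There are constants $c,C,\kappa>0$ such that the following holds. Let $v$ and $w$ be potentials of range $R$ with the same scattering length $\fa$. Let $E>0$ and $T,\mu\le2E$. Put $D=1$ for fermions and $D=1+|\log(E\fa^2)|$ for bosons. If $DER^2\le c$, then
$$
|p_v(T,\mu)-p_w(T,\mu)|\le CE^2D^C(ER^2)^\kappa .
$$
\end{theorem}

\begin{remark}
\begin{enumerate}[label=\bf\arabic*.]
\item No constant depends on the potential. For fixed $v$ the last term in \eqref{eq:main} is of order $e^{-2\kappa/\delta}$.
\item In Section~\ref{sec:coeff} we find that for $\mu=1$ and $T\to0$
\begin{equation}\label{eq:c2low}
c_2=\frac1{4\pi}\Big(2\log2+\frac14-\gamma_{\rm E}\Big)+\frac{\pi T^2}{24}+O(T^{5/2}).
\end{equation}
At the endpoint $T=0$ the first three terms of \eqref{eq:main} are thus the Legendre transform of \eqref{eq:ERZ}. We only treat the case where both spin states have the same chemical potential.
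\item For bosons, universality is known to second order at $T=0$ \cite{FGJMO} and to first order at $T>0$ \cite{DMS,MS}. Theorem~\ref{thm:univ} gives it beyond all orders in $\delta$. This includes the region of the Berezinskii--Kosterlitz--Thouless transition.
\end{enumerate}
\end{remark}

\subsection{Trial state and proof idea}
By scaling we take $E=1$ from now on, so that $\delta=1/|\log\fa|$. We write $A\lesssim B$ for $A\le CB$, and $\kappa$ denotes a positive universal constant that may change from one statement to the next. Let $p_{v,L}$ be the pressure on the torus of side $L\ge10$.

Near a collision of two particles, an eigenfunction of $\cH_v$ should be a multiple of the scattering solution of $v$. We remove this factor and insert the scattering solution of $w$. Doing so for all eigenfunctions turns the Gibbs state of $\cH_v$ into a trial state for $\cH_w$. The change of entropy is estimated as in \cite{HJ}. The change of energy is bounded by a quantity that measures how far the eigenfunctions are from the assumed form. To see that this quantity is small we apply the same construction with $w=v$ and use that the Gibbs state is a minimizer. The result is the following lemma.

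\begin{lemma}\label{lem:jastrow}
Under the assumptions of Theorem~\ref{thm:univ}, and for $T>0$,
$$|p_{v,L}-p_{w,L}|\le C(DL)^CR^\kappa .$$
\end{lemma}

We use this to replace $v$ by a weak potential $gu_b$, where $u_b=(\pi b^2)^{-1}\1_{\{|x|\le b\}}$. In the end $b$ will be a high power of $\delta$. We also smear the particles on a still shorter scale. Let $\eta$ be a fixed smooth radial probability density on the unit disc, rescaled to the disc of radius $1/\Lambda$, where $\Lambda=b^{-K}$. We denote convolution with $\eta$ by the same letter. Let $\cV_b$ be the second quantization of the two-body operator $(\eta\otimes\eta)u_b(x-y)(\eta\otimes\eta)$, and let $\cN_\eta$ be that of the one-body operator $\eta^2$. For fermions on a torus both are bounded. The next proposition removes the dependence on $L$ and fixes $K$.

\begin{proposition}\label{prop:loc}
Let $0<T\le2$.
\begin{enumerate}[label=\rm(\roman*)]
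\item Under the assumptions of Theorem~\ref{thm:univ}, $|p_{v,L}-p_v|\le CDL^{-1/2}$.
\item There is a universal $K\ge2$ such that for fermions, small $b$, $0\le g\le1$, $|\nu|\le1$ and $\mu+\nu\le2$,
$$
\limsup_{L\to\infty}\Big|\frac T{L^2}\log\tr e^{-\beta(\cH_0+g\cV_b-\mu\cN-\nu\cN_\eta)}-p_{gu_b}(T,\mu+\nu)\Big|\le Cb .
$$
\end{enumerate}
\end{proposition}

For the weak potential perturbation theory converges. We need a radius of convergence that is larger than any fixed power of $b$ and of $T$. Below, the counterterm $\nu$ keeps the Fermi circle in place. The parameter $z$ will allow us to undo the resulting shift of the chemical potential by a dilation.

\begin{lemma}\label{lem:soft}
Let $\vep>0$ and $0<T_0\le1$, and let $b$ be small enough depending on $\vep$ and $T_0$. For each $(T,\mu)\in\cP$ with $T\ge b$ there are analytic functions $\nu$ and $P$ on $\{|z-1|<\frac1{10},\ |g|<b^\vep\}$ with $|\nu|\le\frac1{100}$ and $|P|\le C_{\vep,T_0}$. For real $z$ and $g$ they are real, and
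\begin{equation}\label{eq:P}
P(z,g)=\lim_{L\to\infty}\frac T{L^2}\log\tr\exp\Big(-\beta\big[z(\cH_0-\mu\cN)+g\cV_b-\nu(z,g)\cN_\eta\big]\Big).
\end{equation}
If $T\ge T_0$, then $\nu=0$.
\end{lemma}

We now deduce the theorems from these three statements.

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Combine Lemma~\ref{lem:jastrow} with Proposition~\ref{prop:loc}(i), taking for $L$ a sufficiently small power of $1/R$. The case $T=0$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:univ} it suffices to treat hard discs of range $\fa=e^{-1/\delta}$. Call their pressure $p(T,\mu;\fa)$. It is bounded, so we may assume that $\delta$ is small depending on $n$.

\emph{Analytic approximations.} Let $\vep>0$ and $r_b=b^\vep/20$. We claim that for small $b$ and every $(T,\mu)\in\cP$ there is an analytic function $\Pi_b$ on $\{|\delta|<r_b\}$ with
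\begin{equation}\label{eq:approx}
|\Pi_b|\le C_\vep,\qquad|p(T,\mu;e^{-1/\delta})-\Pi_b(\delta)|\le Cb^\kappa\quad\text{for }0<\delta<r_b .
\end{equation}
The pressure is convex, nondecreasing and bounded as a function of $T\in[0,1]$. Hence
\begin{equation}\label{eq:LipT}
0\le p(T,1;\fa)-p(0,1;\fa)\le CT,
\end{equation}
and it is enough to prove the claim for $T\ge b$.

By \eqref{eq:G} below, $gu_b$ has scattering length $\fa'$ if $g=G(1/\log(b/\fa'))$, where $G(y)=4\pi y+\pi y^2+\dots$ is analytic near $0$. Take $\nu$ and $P$ from Lemma~\ref{lem:soft} with $T_0=1$, and consider the equations
\begin{equation}\label{eq:zg}
g=z\,G\Big(\frac{\delta}{1-\delta\log(\sqrt z/b)}\Big),\qquad z=1-\nu(z,g).
\end{equation}
For $|\delta|<r_b$ the first equation gives $|g|<b^\vep$. Inserting it into the second gives a contraction on $\{|z-1|\le\frac1{20}\}$, by Cauchy's estimate. So there is a solution that is analytic in $\delta$ and real for real $\delta$. We set $\Pi_b(\delta)=zP(z,g)$.

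Let $0<\delta<r_b$. Since $\mu=1$ or $\nu=0$, we have $\mu+\nu/z=\mu/z$. The potential $(g/z)u_b$ has scattering length $\fa\sqrt z<b$. Proposition~\ref{prop:loc}(ii) and Theorem~\ref{thm:univ} therefore give
$$
zP(z,g)=z^2p(T/z,\mu/z;\fa\sqrt z)+O(b^\kappa)=p(T,\mu;\fa)+O(b^\kappa),
$$
where the last step is scaling. This proves \eqref{eq:approx}.

\emph{The expansion.} Let $b_l=2^{-l}$ for $l\ge l_0$, and write $r_l$ and $\Pi_l$ accordingly. Put $h_{l_0}=\Pi_{l_0}$ and $h_l=\Pi_l-\Pi_{l-1}$. The function $h_l$ is bounded on the disc of radius $r_l$ and is $O(b_l^\kappa)$ on the segment $(0,r_l)$. By the two-constants theorem for the slit disc there is a universal $\theta\in(0,1)$ with
$$|h_l|\le C_\vep b_l^{\kappa\theta}\quad\text{on }\{|\delta|\le r_l/2\}.$$
Given $n$, choose $\vep<\kappa\theta/(n+1)$. Let $t_l$ be the Taylor polynomial of $h_l$ of degree $n$. By Cauchy's estimate $\sum_lt_l$ converges to a polynomial $\sum_{k\le n}c_k\delta^k$ whose coefficients are bounded on $\cP$.

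Given a small $\delta>0$, let $i$ be the largest index with $\delta\le r_i/4$. The quantity $|h_l(\delta)-t_l(\delta)|$ for $l\le i$, and the quantity $|t_l(\delta)|$ for $l>i$, are both at most $C_nb_l^{\kappa\theta}(\delta/r_l)^{n+1}$. Since $\delta\gtrsim r_i$, the error in \eqref{eq:approx} for $b=b_i$ obeys the same bound with $l=i$. Summing over $l$ gives \eqref{eq:main}. Asymptotic expansions are unique, so the $c_k$ do not depend on $n$ or on $\vep$. The first three are computed in Section~\ref{sec:coeff}.
\end{proof}

\section{Preliminaries}
Throughout, $\chi:\R\to[0,1]$ is a fixed smooth even function that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$.

\subsection{Scattering Length}\label{sec:scat}
Let $B_s$ be the disc of radius $s>R$. Among functions equal to $1$ on $\partial B_s$, the minimum of $\int_{B_s}(2|\nabla\phi|^2+v|\phi|^2)$ has the form $4\pi/\log(s/\fa)$. This defines $\fa\le R$. The minimizer is $f_v/\log(s/\fa)$, where $f_v\ge0$ is radial and nondecreasing and equals
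$$f(x):=\log(|x|/\fa)$$
for $|x|\ge R$; see \cite[Appendix C]{LSSY}. Applying the minimum property to the root mean square of $\psi$ over circles gives Dyson's inequality \cite{Dyson},
\begin{equation}\label{eq:Dyson}
\int_{B_s}\big(2|\nabla\psi|^2+v|\psi|^2\big)\ge\frac2{s\log(s/\fa)}\int_{\partial B_s}|\psi|^2 .
\end{equation}
Equality holds for $\psi=f_v$.

For $v=gu_b$ the function $f_v$ is proportional to the Bessel function $I_0(t|x|/b)$ on $B_b$, where $t^2=g/2\pi$. Hence $1/\log(b/\fa)=tI_1(t)/I_0(t)=t^2/2-t^4/16+\dots$. Inverting this series gives
\begin{equation}\label{eq:G}
g=G\big(1/\log(b/\fa)\big),\qquad G(y)=4\pi y+\pi y^2+O(y^3).
\end{equation}

\subsection{A Priori Bounds}
\begin{lemma}\label{lem:apriori}
Let $DR^2\le c$, and let $\Xi=\tr e^{-\beta(\cH_v-\mu\cN)}$ with periodic or Dirichlet boundary conditions. For $T,\mu\le10$ we have $0\le T\log\Xi\le CDL^2$. For $T,\mu\le2$ the following holds in addition.
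\begin{enumerate}[label=\rm(\roman*)]
\item In the Gibbs state, the $k$-th moment of $X=2+\cH_v+(1+|\mu|)\cN$ is at most $C_k(DL^2)^k$.
\item Adding $t(\cH_v+\cN)$ to $\cH_v$, with $|t|\le\frac14$, changes $T\log\Xi$ by at most $CDL^2|t|$.
\end{enumerate}
For fermions the lemma holds for every nonnegative two-body interaction.
\end{lemma}

\begin{proof}
The vacuum gives $\Xi\ge1$. For fermions the upper bound follows from $\cH_v\ge\cH_0$.

For bosons let $R<s\le1$. The Poincar\'e inequality and \eqref{eq:Dyson} give
$$\int_{B_{2s}}|\psi|^2\lesssim Ds^2\int_{B_{2s}}\big(2|\nabla\psi|^2+v|\psi|^2\big).$$
Divide the box into squares of side $s$. Fix all particles but one, and select one fixed particle in each square that contains any. The discs of radius $2s$ around the selected particles cover these squares and have bounded overlap. Hence each particle that shares its square with another one contributes at least $c'/(Ds^2)$ to the energy. This gives $\cH_v\ge c'(Ds^2)^{-1}(\cN-L^2/s^2)$. With $s^2$ a small multiple of $1/D$ we get $\cH_v\ge22\cN-CDL^2$. Thus $\cH_v-\mu\cN\ge\frac12\cH_0+\cN-CDL^2$, which implies the upper bound.

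For (i), the Gibbs expectation of $e^{(X-2)/2T}$ is at most $\tr e^{-(\cH_v-7\cN)/2T}\le e^{CDL^2/T}$, and Markov's inequality applies. For (ii), note that $T\log\Xi$ is a convex function of $t\in[-\frac12,\frac12]$ with values in $[0,CDL^2]$.
\end{proof}

\subsection{Entropy}
Let $S(\Gamma)=-\tr\Gamma\log\Gamma$. In \cite{HJ} the inequality of Fannes \cite{Fannes} is applied after a truncation to finitely many eigenvalues. We do not know the eigenvalues of our state, so we use a one-sided variant in which a second moment replaces the dimension.

\begin{lemma}\label{lem:fannes}
If $\Gamma$ and $\Gamma'$ are density matrices with $\|\Gamma-\Gamma'\|_1\le d$, then
$$S(\Gamma')\ge S(\Gamma)-d-\big(d\,\tr\Gamma(\log\Gamma)^2\big)^{1/2}.$$
\end{lemma}

\begin{proof}
The eigenvalues in decreasing order satisfy $\sum_i|\lambda_i-\lambda_i'|\le d$; see for instance \cite[Section 4]{HJ}. Let $h(x)=-x\log x$. If $\lambda'\ge\lambda$, then $h(\lambda)-h(\lambda')\le\lambda'-\lambda$, because $h'\ge-1$. If $\lambda'<\lambda$, then $h(\lambda)-h(\lambda')\le(\lambda-\lambda')|\log\lambda|$. Sum over $i$, and apply the Cauchy--Schwarz inequality to the terms of the second kind.
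\end{proof}

\section{Proof of Lemma~\ref{lem:jastrow}}
\subsection{Exchanging the Jastrow factor}
Put $r=\sqrt R$. We call an $N$-particle function \emph{separated} if it vanishes whenever there are two distinct pairs of particles, each at distance at most $4r$. The pairs may share a particle.

For a pair $i<j$ we use the relative coordinate $x=x_i-x_j$, and we denote by $y$ the center of mass together with all other positions. We normalize $\nabla_y$ so that the full gradient satisfies $|\nabla\Psi|^2=2|\nabla_x\Psi|^2+|\nabla_y\Psi|^2$. For $2R\le s\le2r$ define
\begin{equation}
I_v(\Psi,s)=\sum_{i<j}\int\Big[\int_{B_s}\big(|\nabla\Psi|^2+v(x)|\Psi|^2\big)\dd x-\frac2{s\log(s/\fa)}\int_{\partial B_s}|\Psi|^2\Big]\dd y .
\end{equation}
This is nonnegative by \eqref{eq:Dyson}. For separated $\Psi$ it is at most $\langle\Psi,\cH_v\Psi\rangle$. Since $f$ is harmonic, an integration by parts over the annulus $A_s=B_{2s}\setminus B_s$ gives
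\begin{equation}\label{eq:annulus}
I_v(\Psi,2s)-I_v(\Psi,s)=\sum_{i<j}\int\!\!\int_{A_s}f^2\,|\nabla(\Psi/f)|^2\,\dd x\,\dd y .
\end{equation}

Let $\Psi$ be separated and $2R\le s\le r$. We define $J_s\Psi$ by changing $\Psi$ in each tube $\{|x_i-x_j|<2s\}$. There, let $\Phi=\Psi/f$ on $A_s$, let $\overline\Phi(y)$ be the average of $\Phi(\cdot,y)$ over $A_s$, and set
\begin{equation}
J_s\Psi=f_w(x)\Big[\overline\Phi+\big(1-\chi(|x|/s)\big)(\Phi-\overline\Phi)\Big].
\end{equation}
On $B_s$ this means $J_s\Psi=f_w\overline\Phi$. Outside the tubes we set $J_s\Psi=\Psi$.

The definition is consistent. If a fiber $B_{2s}\times\{y\}$ meets the tube of another pair, then that pair is at distance at most $4s$ on the whole fiber. So $\Psi$ and $J_s\Psi$ both vanish on it. The map $J_s$ commutes with permutations, and hence preserves the statistics.

\begin{lemma}\label{lem:exchange}
There is a universal $C_0>1$ such that for separated $\Psi$
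\begin{align}
\langle J_s\Psi,\cH_wJ_s\Psi\rangle&\le\langle\Psi,\cH_v\Psi\rangle+(C_0-1)I_v(\Psi,2s)-C_0I_v(\Psi,s),\label{eq:exch}\\
\|J_s\Psi-\Psi\|^2&\le C_0\sum_{i<j}\|\1_{\{|x_i-x_j|<2s\}}\Psi\|^2 .\label{eq:exch2}
\end{align}
\end{lemma}

\begin{proof}
On $B_s$ we have $0\le f_w\le\log(s/\fa)$. On $A_s$ we have $f_w=f$ and $\log(s/\fa)\le f\le2\log(s/\fa)$, because $s\ge2\fa$. This gives \eqref{eq:exch2}.

The functions $\Psi$ and $J_s\Psi$ agree outside the tubes and on their boundaries. The difference of the two energies is therefore $I_w(J_s\Psi,2s)-I_v(\Psi,2s)$. Since $f_w$ gives equality in \eqref{eq:Dyson},
$$
I_w(J_s\Psi,s)=\sum_{i<j}\int\!\!\int_{B_s}f_w^2|\nabla_y\overline\Phi|^2\le\sum_{i<j}\int\!\!\int_{A_s}f^2|\nabla_y\Phi|^2 .
$$
By \eqref{eq:annulus} for $J_s\Psi$ and the Poincar\'e inequality on $A_s$,
$$
I_w(J_s\Psi,2s)-I_w(J_s\Psi,s)\lesssim\sum_{i<j}\int\!\!\int_{A_s}f^2|\nabla\Phi|^2 .
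$$
Adding the two bounds and using \eqref{eq:annulus} for $\Psi$ gives $I_w(J_s\Psi,2s)\le C_0(I_v(\Psi,2s)-I_v(\Psi,s))$. This is \eqref{eq:exch}.
\end{proof}

\subsection{Trial state}
Let $\Gamma=\sum_n\lambda_n|\Psi_n\rangle\langle\Psi_n|$ be the Gibbs state of $\cH_v$ on the torus. We take $\Psi_n$ with particle number $N_n$ and energy $E_n$, and write $X_n$ for the corresponding value of $X$. In this section $Y$ stands for any quantity of the form $C(DL)^C$. We may assume that $Yr$ is small, since otherwise Lemma~\ref{lem:jastrow} follows from Lemma~\ref{lem:apriori}.

We first make the eigenfunctions separated by multiplying them with
$$
\Theta=\prod_{\{i,j\}\ne\{k,l\}}\Big(1-\chi\Big(\frac{|x_i-x_j|}{4r}\Big)\chi\Big(\frac{|x_k-x_l|}{4r}\Big)\Big).
$$
Since $v\ge0$, we have $|e^{-t\cH_v}\Psi|\le e^{t\Delta}|\Psi|$ pointwise, where $|\cdot|$ is the norm in spin space. This follows from the Trotter formula for bounded $v$ and from monotone convergence of forms in general. Thus $|\Psi_n|\le e\cdot e^{t\Delta}|\Psi_n|$ with $t=1/X_n$.

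In the variable of one particle, $e^{t\Delta}$ maps $L^2$ to $L^\infty$ with norm at most $Ct^{-1/2}$. So in the state $\Psi_n$ a given pair is at distance at most $8r$ with probability at most $Cr^2X_n$. Of two distinct pairs, each contains a particle that does not belong to the other. Using the smoothing in these two variables, both pairs are at distance at most $8r$ with probability at most $Cr^4X_n^2$. As $|\nabla\Theta|\lesssim N_n^4/r$, we obtain with \eqref{eq:exch2}
\begin{equation}\label{eq:cut}
\langle\Theta\Psi_n,\cH_v\Theta\Psi_n\rangle\le E_n+CX_n^Cr,\qquad\|J_s\Theta\Psi_n-\Psi_n\|\le CX_n^Cr .
\end{equation}

Our trial state is
$$
\Gamma_s=Z_s^{-1}\sum_n\lambda_n|J_s\Theta\Psi_n\rangle\langle J_s\Theta\Psi_n|,
$$
where $Z_s$ normalizes the trace. By \eqref{eq:cut} and Lemma~\ref{lem:apriori}(i),
$$
|Z_s-1|+\|\Gamma_s-\Gamma\|_1+|\mu\tr\cN(\Gamma_s-\Gamma)|\le Yr .
$$
Moreover $-T\log\Gamma=\cH_v-\mu\cN+T\log\Xi$, so $T^2\tr\Gamma(\log\Gamma)^2\le Y$. Lemma~\ref{lem:fannes} yields $TS(\Gamma_s)\ge TS(\Gamma)-Y\sqrt r$.

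Set $I(s)=\sum_n\lambda_nI_v(\Theta\Psi_n,s)$, so that $0\le I(s)\le Y$. The Gibbs variational principle for $\cH_w$, together with \eqref{eq:exch} and \eqref{eq:cut}, now gives
\begin{equation}\label{eq:key}
L^2(p_{v,L}-p_{w,L})\le(C_0-1)I(2s)-C_0I(s)+Y\sqrt r,\qquad2R\le s\le r .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:jastrow}]
The function $I$ does not depend on $w$. Taking $w=v$ in \eqref{eq:key} gives
$$I(s)\le(1-C_0^{-1})I(2s)+Y\sqrt r .$$
As in the hole-filling argument of Widman \cite{Widman}, we iterate this over the dyadic scales between $4R$ and $r=\sqrt R$. The result is $I(4R)\le YR^\kappa$. Now \eqref{eq:key} with the given $w$ and $s=2R$ shows that $p_{v,L}-p_{w,L}\le YR^\kappa$. Exchanging $v$ and $w$ completes the proof.
\end{proof}

\section{Proof of Lemma~\ref{lem:soft}}
We use the fermionic tree expansion \cite{GK,Les,SW} and the decomposition of the Fermi circle into sectors \cite{FMRT,DR,FKT}. The analysis is shorter than in these works because we only need the radius $b^\vep$. We can afford to lose a fixed constant at every scale, provided that consecutive scales are far apart. Their ratio is governed by a large integer $M$, chosen at the end. Constants that may depend on $M$ are written $C_M$ or $c_M$. All other constants are independent of $M$.

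We work on $\R^2$ until Section~\ref{sec:finite}.

\subsection{Integrating one scale}
Let $\xi(k)=k^2-\mu$. By the Duhamel expansion and Wick's rule, the Taylor series in $(g,\nu)$ of the logarithm in \eqref{eq:P} consists of the free term and the sum of all connected Feynman graphs. The vertices are $-g\mathsf V+\nu\sN$. Here $\mathsf V$ is the instantaneous quartic vertex with kernel $u_b$, and $\sN$ is the local quadratic vertex. The propagator is diagonal in spin and antiperiodic in the time $t$. Its spatial Fourier transform is
\begin{equation}\label{eq:C}
C(t,k)=\hat\eta(k)^2\frac{e^{-tz\xi(k)}}{1+e^{-\beta z\xi(k)}},\qquad0<t\le\beta .
\end{equation}
At frequency $k_0\in\pi T(2\Z+1)$ it equals $\hat\eta^2/\Omega$, where $\Omega=z\xi-ik_0$. Note that $|\Omega|\gtrsim|k_0|+|\xi|$.

A \emph{leg} consists of a point of space-time, a spin and an orientation. An \emph{interaction} is a sequence $W=(W_m)_{m=2,4,\dots}$ of translation invariant antisymmetric kernels in $m$ legs, half of which are incoming. The kernels may be measures. For a propagator $C$, let $\cR_CW$ be the interaction given by all connected graphs with vertices $W$, lines $C$ and at least two external legs. Let $\cE_CW$ be the sum of the connected graphs without external legs, per unit volume of space-time. As formal series,
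\begin{equation}\label{eq:semigroup}
\cR_{C+C'}=\cR_{C'}\cR_C,\qquad\cE_{C+C'}=\cE_C+\cE_{C'}\cR_C .
\end{equation}

Given $\omega>0$, let $|W_m|$ be the supremum over one leg of the integral over the other legs of the modulus of $W_m$, with the weight $1+\omega\operatorname{diam}\{x_1,\dots,x_m\}$. Put $\|W\|_h=\sum_mh^m|W_m|$. The \emph{decay constant} $\alpha$ of $C$ is its norm as a kernel in two legs. We call $\gamma$ a \emph{determinant bound} for $C$ if
$$|\det(\langle e_i,e_j'\rangle C(x_i,x_j'))_{i,j\le n}|\le\gamma^{2n}$$
for all $n$, all legs and all unit vectors $e_i,e'_j$.

If $C(x,x')=\langle a_x,a'_{x'}\rangle$ with vectors of norm at most $\gamma$, then $\gamma$ is a determinant bound by Gram's inequality. By a theorem of de Siqueira Pedra and Salmhofer \cite{PS}, the same $\gamma$ is a determinant bound for $\1_{\{t>t'\}}\langle a_x,a'_{x'}\rangle$. For a sum of kernels of these two kinds, the sum of the bounds is a determinant bound.

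The following estimate is standard \cite{SW}.

\begin{lemma}\label{lem:step}
Suppose that $y:=\alpha\gamma^{-2}\|W\|_{4\gamma}\le\frac12$. Then the series for $\cR_CW$ and $\cE_CW$ converge and are analytic in $W$, and $|\cE_CW|\le2\|W\|_{4\gamma}$. In the norm $\|\cdot\|_\gamma$, the part of $\cR_CW$ that is linear in $W$ is at most $\|W\|_{4\gamma}$, and the rest is at most $2y\|W\|_{4\gamma}$.
\end{lemma}

\begin{proof}
The tree formula \cite{Les,SW} writes the sum over connected contractions of $n$ vertices as a sum over spanning trees. Each tree line carries $C$. The remaining contracted legs give an average of determinants of the above form, so each of them costs $\gamma$.

The weight of the external legs is at most the product of the weights of the vertices and of the tree lines. Integration along the tree thus gives $\alpha^{n-1}\prod_i|W_{m_i}|$. A vertex with $m$ legs and tree degree $d$ has the combinatorial factor $\frac{m!}{(m-d)!}(2\gamma)^{m-d}$, since every leg outside the tree is contracted or external. For $n\ge2$ there are $(n-2)!/\prod_i(d_i-1)!$ trees with degrees $d_i$, and $\sum_id_i=2(n-1)$. Finally, $\sum_dd\binom md\gamma^d(2\gamma)^{m-d}\le(4\gamma)^m$. Including the factor $1/n!$, the term of order $n$ is at most $y^{n-1}\|W\|_{4\gamma}$.
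\end{proof}

\subsection{Scales and norms}
Let $\omega_j=M^{-2j}$. Let $j_-$ be the largest negative integer with $\omega_{j_-}\ge\Lambda^2$. Let $j_+$ be the largest positive integer with $2\omega_{j_+}\ge\pi T$, and put $j_+=0$ if there is none. We take $M$ so large that $j_+=0$ for $T\ge T_0$. In particular $j_+\ge1$ implies $\mu=1$.

We decompose $C=\sum_{j=j_-}^{j_+}C_j$. At scale $j$ we use the weight with $\omega=\min\{1,\omega_j\}$. We will check that, with a universal $C_1$, one may take
\begin{equation}\label{eq:ag}
\alpha_j=\frac{C_M}{\omega_j},\qquad\gamma_j^2=\begin{cases}C_1M^{2-2j},&j\le0,\\ C_1M^{-3j},&j\ge1.\end{cases}
\end{equation}

\paragraph{Short times.} For $j<0$ and $t\in\R$ let
$$
F_j(t,k)=\hat\eta(k)^2e^{-|t|z\xi(k)}\big[\chi(\omega_jt)-\chi(\omega_{j-1}t)\big],
$$
where the last term is omitted for $j=j_-$. Let $C_j$ be the antiperiodic function that equals $F_j$ for $0<t\le\beta$. For times $t,t'\in[0,\beta)$ this means
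$$C_j(t-t')=\1_{\{t>t'\}}F_j(t-t')-F_j(t-t'+\beta).$$
Both translates of $F_j$ have Gram representations whose squared constant is the $L^1(\R^3)$ norm of the Fourier transform of $F_j$. For $j>j_-$, a smooth dyadic piece $|t|\sim\tau$ contributes at most $C\int e^{-c\tau k^2}\dd k\lesssim1/\tau$ to this norm. The total is at most $C\omega_{j-1}$. For $j=j_-$ the integral over frequencies is bounded uniformly in $k$, and the norm is at most $C\int\hat\eta^2\lesssim\Lambda^2$. The kernel of $e^{-tz\xi}$ has bounded weighted $L^1$ norm for $t\le1$, so the decay constant is at most $C/\omega_j$. This proves \eqref{eq:ag} for $j<0$.

\paragraph{The remaining scales.} An integration by parts shows that $C-\sum_{j<0}C_j$ is the continuous function with Fourier transform
$$
\hat\eta^2\,\frac{\phi(\Omega/M^2)}{\Omega},\qquad\phi(\zeta)=-\int_0^\infty\chi'(t)e^{-t\zeta}\dd t .
$$
The function $\phi$ and its derivatives decrease rapidly in $\operatorname{Re}\zeta\ge-1$. Put $\chi_j=\chi(|k_0+i\xi|/\omega_j)$. We obtain $C_0$ by multiplying the last display with $1-\chi_1$, and $C_j$ for $j\ge1$ by multiplying with $\chi_j-\chi_{j+1}$. Since $|k_0|\ge\pi T$, the terms with $j>j_+$ vanish. Comparing the sum with an integral gives
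\begin{equation}\label{eq:mats}
T\sum_{k_0}\int\frac{\dd\xi}{|\Omega|(1+|\Omega|/\omega)^3}\lesssim\omega\qquad\text{for all }\omega>0 .
\end{equation}
With $\omega=M^2$ this gives the Gram bound for $C_0$. The symbol of $C_0$ is a Schwartz function with seminorms bounded in terms of $M$. Poisson summation in time then gives the decay bound.

\paragraph{Sectors.} For $j\ge1$ let $\zeta_s$, $s\in\Z/M^j\Z$, be a smooth partition of unity in the angle of $k$, made of translates of one bump of width of order $M^{-j}$. Put
$$\chi_{j,s}=\chi\big(|k_0+i\xi|/2\omega_j\big)\zeta_s .$$
These functions sum to $1$ on the supports of $C_j$ and of all $\chi_{j+1,s'}$. Each lives in a box with sides of order $\omega_j,\omega_j,\sqrt{\omega_j}$, the long side being tangent to the Fermi circle. When the box is rescaled to unit size, the functions $k_0/\omega_j$, $\xi/\omega_j$ and $\zeta_s$ have bounded derivatives of all orders. So the kernel of $\chi_{j,s}$ has weighted $L^1$ norm at most $C$.

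We add a sector $s$ to the labels of a leg, and define $|W_m|_j$ as the norm of the kernel $(\chi_{j,s_1}\otimes\dots\otimes\chi_{j,s_m})W_m$. Between the labels $s$ and $s'$ we use the propagator $\tilde\zeta_sC_j\tilde\zeta_{s'}$, where $\tilde\zeta_s$ is a slightly wider bump that equals $1$ on the support of $\zeta_s$. Summing over the labels of an internal line reproduces $C_j$. Hence Lemma~\ref{lem:step} applies to $\cR_{C_j}$ in these norms. By \eqref{eq:mats} the squared Gram constant is at most $C\omega_jM^{-j}$. The labelled propagator vanishes unless $s$ and $s'$ are close, and the same rescaling bounds its decay constant by $C_M/\omega_j$. This completes the proof of \eqref{eq:ag}.

For $j\le0$ let $|W_m|_j$ be the norm without sectors. For all $j$ set
$$
\tn{W}_j=\frac1{\omega_j\gamma_j^2}\sum_m(4\gamma_j)^m|W_m|_j,\qquad\tn{W}_j^-=\frac1{\omega_j\gamma_j^2}\sum_m\gamma_j^m|W_m|_j .
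$$
Then $\tn{\sN}_j\lesssim1/\omega_j$, and the quantity $y$ of Lemma~\ref{lem:step} equals $C_M\tn{W}_j$.

\subsection{Changing the scale}
\begin{lemma}\label{lem:scale}
There is a universal $A\ge1$ such that the following holds for large $M$.
\begin{enumerate}[label=\rm(\roman*)]
\item For all $j$ we have $\tn{W}_{j+1}\le K_M\tn{W}_j^-$, where $K_M\ge1$ depends only on $M$.
\item If $j\ne0$ and $W_2=0$, then $\tn{W}_{j+1}\le A\tn{W}_j^-$.
\item Let $j\ge1$, and let $W=W_2$ be invariant under rotations of space and of spin. Then there is a number $B_j(W)$, linear in $W$ and real for real $W$, with
$$|B_j(W)|\le A\omega_j\tn{W}_j^-,\qquad\tn{W-B_j(W)\sN}_{j+1}\le A\tn{W}_j^- .$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $j<0$ we have $\tn{W_m}_{j+1}=4^mM^{4-m}\tn{W_m}_j^-$, which gives (i) and (ii). For $j=0$ we have $|W_m|_1\le(CM)^m|W_m|_0$ and $4CM\gamma_1\le\gamma_0$, which gives (i).

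Let $j\ge1$. Call the sectors of scale $j$ coarse and those of scale $j+1$ fine. A fine cutoff is unchanged when it is multiplied by the sum of the boundedly many coarse cutoffs that meet it. Therefore $|W_m|_{j+1}\le C^mN_m|W_m|_j$. Here $N_m$ is the largest number of ways to choose fine sectors that meet $m$ given coarse ones and are compatible with conservation of momentum, one fine sector being prescribed. Consequently
\begin{equation}\label{eq:count}
\tn{W_m}_{j+1}\le C^mM^{5-3m/2}N_m\tn{W_m}_j^- .
\end{equation}
There are at most $CM$ choices for each leg, and at most $Cm$ for the last one once the others are fixed. So $N_m\le C^mM^{m-2}$, and the factor in \eqref{eq:count} is at most $C^mM^{3-m/2}$. This proves (i). For $m\ge6$ and large $M$ the factor is bounded by a universal constant.

For $m=4$ we use the geometry of the circle, as in \cite{Fef,FMRT}. Let $k_1+k_2=k_3+k_4$ with $|k_i|=1+O(\omega_{j+1})$. Let $e_i$ be the directions of the $k_i$ and $\theta_i$ their angles. Then $e_2=e_3+e_4-e_1+O(\omega_{j+1})$, and so
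$$
|e_3+e_4-e_1|^2-1=8\sin\frac{\theta_3-\theta_1}2\,\sin\frac{\theta_4-\theta_1}2\,\cos\frac{\theta_3-\theta_4}2=O(\omega_{j+1}).
$$
One of the three trigonometric factors has modulus at least $\frac12$. Hence another one is $O(\sqrt{\omega_{j+1}})$, which is the width of a fine sector. Up to this error, either $(e_3,e_4)=(e_1,e_2)$, or $(e_3,e_4)=(e_2,e_1)$, or $(e_2,e_4)=(-e_1,-e_3)$. Thus $N_4\le CM$, and \eqref{eq:count} gives (ii).

For (iii), identify $W$ with a scalar function of $x=(t,\mathbf x)$, in such a way that $\sN$ is the delta function. Let $w_{ss'}$ be its pieces in coarse sectors, regarded as functions on $\R^3$ supported in $|t|\le\beta/2$. Their sum $w$ is radial in $\mathbf x$, and it can replace $W$ in $|W|_{j+1}$.

Choose a real Schwartz function $\vartheta$ on $\R^3$, radial in $\mathbf x$, with $\vartheta(0)=1$ and with Fourier support in the unit ball. Split $w=w'+w''$, where $w'(x)=\vartheta(\omega_{j+1}x)w(x)$, and split each $w_{ss'}$ in the same way. This enlarges the supports in spatial momentum by at most $\omega_{j+1}$. So only boundedly many pairs $s,s'$ contribute near a given fine sector. Since
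$$|1-\vartheta(\omega_{j+1}x)|(1+\omega_{j+1}|x|)\lesssim\omega_{j+1}|x|=M^{-2}\omega_j|x|,$$
we get $|w''|_{j+1}\lesssim M^{-2}|W|_j$.

A derivative of order $l\ge1$ of the Fourier transform $\hat w'$ is bounded by $C_l\omega_{j+1}^{1-l}\max_{s,s'}\int|x||w_{ss'}|$. This is at most $C_l\omega_{j+1}^{-l}M^{-2}|W|_j$. Moreover $\hat w'$ depends only on $k_0$ and $\xi$. Let $B_j(W)$ be its value at $k_0=\xi=0$, so that $|B_j(W)|\lesssim|W|_j$. On the rescaled box of a fine sector, $\hat w'-B_j(W)$ and all its derivatives are then $O(M^{-2}|W|_j)$. Hence
$$|W-B_j(W)\sN|_{j+1}\lesssim M^{-2}|W|_j .$$
As $\omega_{j+1}=M^{-2}\omega_j$, this is (iii).
\end{proof}

\subsection{The iteration}
Let $\sigma=c_M(3A)^{-4(j_+-j_-)}$ with $c_M$ small. Put
$$
q_j=(3A)^{j-j_-}\sigma^{3/2}\ \text{ for }j\le0,\qquad q_j=K_M(3A)^{j-j_-}\sigma^{3/2}\ \text{ for }j\ge1 .
$$
Then $\sigma^{3/2}\le q_j\le\sigma^{5/4}$ for all scales. Since $T\ge b$ and $\Lambda=b^{-K}$, we have $j_+-j_-\le2+(K+1)|\log b|/\log M$. We fix $M$ so large that $\sigma^2\ge b^\vep$ for small $b$.

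We first treat the local quadratic terms as free parameters. Let $|g|<\sigma^2$ and $|\nu_j|<\sigma\omega_j$ for $1\le j\le j_+$. Put $\nu=\nu_1$, or $\nu=0$ if $j_+=0$, and let $\nu_j=\nu$ for $j\le0$. Starting from $Q_{j_-}=-g\mathsf V$, define
\begin{equation}\label{eq:flow}
W^j=\nu_j\sN+Q_j,\qquad Q_j'=\cR_{C_j}W^j-\nu_j\sN,\qquad Q_{j+1}=Q_j'-B_j\sN .
\end{equation}
Here $B_j=0$ for $j\le0$. For $j\ge1$, $B_j$ is the number that Lemma~\ref{lem:scale}(iii) assigns to the two-leg part of $Q_j'$. All these interactions are invariant under rotations of space and of spin.

We claim that they are analytic in $z$, $g$ and the $\nu_i$, and that
\begin{equation}\label{eq:ind}
\tn{Q_j}_j\le q_j .
\end{equation}
For $j<0$ we prove this on a larger domain. At $j=j_-$ we dilate the polydisc of $(g,\nu)$ by the factor $3$. Then $\tn{Q_{j_-}}_{j_-}\lesssim M^2\sigma^2$, so \eqref{eq:ind} holds. In step $j<0$ we shrink the polydisc by the factor $\exp(-2^j)$. The product of these factors exceeds $\frac13$.

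Assume \eqref{eq:ind} for some $j$. Then $\tn{W^j}_j\lesssim\sigma$, and Lemma~\ref{lem:step} gives
\begin{equation}\label{eq:afterstep}
\tn{Q_j'}_j^-\le q_j+C_M\sigma^2\le2q_j,\qquad|\cE_{C_j}W^j|\lesssim\omega_j\gamma_j^2\sigma .
\end{equation}
For $j\ge0$, Lemma~\ref{lem:scale} now gives \eqref{eq:ind} for $j+1$. For $j<0$ it bounds the terms with at least four legs by $2Aq_j$.

It remains to bound the two-leg part of $Q_j'$ for $j<0$. We use that a nonrelativistic particle in the vacuum has no self-energy, cf.\ \cite{Bergman}. By \eqref{eq:semigroup}, $Q_j'$ is a sum of graphs with the original vertices and with propagator $\sum_{i\le j}C_i$. Each line moves strictly forward on the time circle, by at most $2/\omega_j$. Since $\beta\ge1$, a graph that contains a directed cycle has at least $\omega_j/2$ vertices or vanishes.

A two-leg graph without directed cycles has no quartic vertex. Otherwise consider a quartic vertex that is first in the order given by the lines. Its two incoming legs would lead back to two different incoming external legs, and there is only one. So the two-leg part of $Q_j'$ splits into two pieces.

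The first piece is the geometric series of chains of at least two vertices $\nu\sN$. Its norm $\tn{\cdot}_{j+1}$ is at most $C_M\sigma^2\le q_j/2$. The second piece vanishes to order at least $\omega_j/2$ at $(g,\nu)=0$. By \eqref{eq:afterstep} its norm $\tn{\cdot}_{j+1}$ is at most $33M^2q_j$. By the Schwarz lemma, shrinking the polydisc improves this bound by the factor
\begin{equation}\label{eq:gain}
\exp(-2^j\omega_j/2)=\exp\big(-\tfrac12(M^2/2)^{|j|}\big).
\end{equation}
For large $M$ the second piece is then at most $q_j/2$ as well. This proves \eqref{eq:ind}.

Every graph without external legs contains a directed cycle. So for $j<0$ the bound on $\cE_{C_j}W^j$ in \eqref{eq:afterstep} also gains the factor \eqref{eq:gain}. It follows that
\begin{equation}\label{eq:vac}
\sum_j|\cE_{C_j}W^j|\le C_M .
\end{equation}

Finally we choose the $\nu_j$ so that $W^{j+1}=\cR_{C_j}W^j$. For this it suffices that
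$$\nu_j=-\sum_{i=j}^{j_+-1}B_i\qquad\text{for }1\le j\le j_+ .$$
The right side is analytic on the polydisc $\{|\nu_i|<\sigma\omega_i\}$ and is bounded by $C\sigma^{5/4}\omega_j$. By Cauchy's estimate it is a contraction of the polydisc with half the radii, in the norm $\max_i|\nu_i|/\omega_i$. The fixed point is analytic in $(z,g)$ and vanishes at $g=0$. It is real for real $(z,g)$, because the $C_j$ are then real in position space. This defines $\nu(z,g)$, and $|\nu|\le\sigma$.

\subsection{Finite volume}\label{sec:finite}
\begin{proof}[Proof of Lemma~\ref{lem:soft}]
With the $\nu_j$ just chosen, set
$$
P(z,g)=2\int\Big[z\max\{-\xi,0\}+T\log\big(1+e^{-\beta z|\xi|}\big)\Big]\frac{\dd k}{(2\pi)^2}+\sum_j\cE_{C_j}W^j .
$$
This is analytic, and it is bounded by \eqref{eq:vac}. It remains to prove \eqref{eq:P}. Fix a real $z$.

On the torus all propagators and cutoffs are replaced by their periodizations. For large $L$ the bounds \eqref{eq:ag} and Lemma~\ref{lem:scale}(i) remain valid, since they do not use rotations. Start from $-g\mathsf V+\nu(z,g)\sN$, with the function $\nu$ found above, and define $W^{j+1,L}=\cR_{C_j}W^{j,L}$. We claim that on every closed disc inside $\{|g|<\sigma^2\}$ the interaction $W^{j,L}$ is analytic for large $L$, and
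$$\limsup_{L\to\infty}\,\sup_g\tn{W^{j,L}}_j\le\sup_g\tn{W^j}_j\lesssim\sigma .$$

This is clear for $j=j_-$. Suppose that it holds for $j$. By Lemma~\ref{lem:step} and Lemma~\ref{lem:scale}(i), $W^{j+1,L}$ is analytic on every such disc, with a bound on $\tn{\cdot}_{j+1}$ that does not depend on $L$. The tail of its Taylor series in $g$ is therefore small on smaller discs, uniformly in $L$. Each Taylor polynomial is a finite sum of connected graphs. Their propagators and cutoffs are periodizations of bounded functions that decrease rapidly in space. So the norm of such a polynomial converges, as $L\to\infty$, to the norm of the same polynomial on $\R^2$. This proves the claim for $j+1$.

The number of scales does not depend on $L$, and the same argument shows that $\sum_j\cE_{C_j}W^{j,L}$ is analytic and converges to $\sum_j\cE_{C_j}W^j$. Let $\Xi_L(g)$ be the trace in \eqref{eq:P}, which is analytic in $g$. By \eqref{eq:semigroup}, the functions $\Xi_L(g)/\Xi_L(0)$ and $\exp(\beta L^2\sum_j\cE_{C_j}W^{j,L})$ have the same Taylor series. Hence they agree on the disc, and \eqref{eq:P} follows.
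\end{proof}

\section{Proof of Proposition~\ref{prop:loc}}
The argument is the usual comparison of boundary conditions, see \cite{Robinson} and \cite[Section 5]{HJ}. We need it in both directions and also for the smeared interaction. Let the two-body operator $U$ be either $v$ or, for fermions, $g(\eta\otimes\eta)u_b(\eta\otimes\eta)$. Put $K_U=1$ in the first case and $K_U=b^{-2}$ in the second. Write $\cH$ for the Hamiltonian, $p_L$ for the periodic pressure, and $d_L$ for the Dirichlet pressure in a square of side $L$.

\begin{lemma}\label{lem:bc}
The limit $p=\lim d_L=\lim p_L$ exists, and $|p_L-p|\le CDK_UL^{-1/2}$.
\end{lemma}

\begin{proof}
All pressures lie in $[0,CD]$, so we may assume that $K_UL^{-1/2}$ is small. Dirichlet boxes separated by corridors of width $1$ do not interact. Hence $p=\lim d_L$ exists, and
\begin{equation}\label{eq:corr}
\frac{\ell^2}{(\ell+1)^2}\,d_\ell\le\min\{p,\ p_{\ell+1}\}.
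\end{equation}

Let $\ell'=\ell+2\sqrt\ell$. Choose a smooth $\varphi\ge0$, supported in a square of side $\ell'$, with $|\nabla\varphi|\lesssim\ell^{-1/2}$ and such that the translates $\varphi_k=\varphi(\cdot-\ell k)$ satisfy $\sum_{k\in\Z^2}\varphi_k^2=1$. For $n\ge1$, the map $\psi\mapsto(\varphi_k\psi)_{k\in\{1,\dots,n\}^2}$ is an isometry from functions on the torus of side $n\ell$ into a direct sum over $n^2$ squares. Its second quantization $\mathcal J$ maps into the tensor product of their Fock spaces. Let $\cH^{(k)}$ be the Dirichlet Hamiltonians of the squares. We claim that
\begin{equation}\label{eq:IMS}
\mathcal J^*\sum_k\cH^{(k)}\mathcal J\le\cH+CK_U\ell^{-1/2}(\cH+\cN).
\end{equation}

For the kinetic energy this is the IMS formula. The kernel $U(x,y;x',y')$ is multiplied by $\sum_k\varphi_k(x)\varphi_k(y)\varphi_k(x')\varphi_k(y')$. For $U=v$ this factor is at most $1$. The smeared kernel is nonnegative, and the factor is $1+O(\ell^{-1/2})$ on its support. The error is then at most $Cb^{-2}\ell^{-1/2}\sum_{i<j}\1_{\{|x_i-x_j|\le1\}}$. Now $N$ fermions in a square of side $2$ with Neumann conditions have kinetic energy at least $cN^2-CN$. Averaging over grids of such squares bounds the last sum by $C(\cH_0+\cN)$. This proves \eqref{eq:IMS}.

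The min-max principle and Lemma~\ref{lem:apriori}(ii) give $p_{n\ell}\le d_{\ell'}+CDK_U\ell^{-1/2}$. With $n=1$ and \eqref{eq:corr}, this gives the upper bound on $p_L$ and the convergence $p_L\to p$. Letting $n\to\infty$ and using \eqref{eq:corr} again gives $p\le p_{\ell'+1}+CDK_U\ell^{-1/2}$, which is the lower bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
Part (i) is Lemma~\ref{lem:bc}. For (ii), note that $0\le\cN-\cN_\eta\lesssim\Lambda^{-2}\cH_0$. By Lemma~\ref{lem:apriori}(ii) we may replace $\cN_\eta$ by $\cN$. By Lemma~\ref{lem:bc} it then suffices to compare the models with and without smearing on the torus of side $L=b^{-6}$. On an $N$-particle function $\Psi$ their quadratic forms differ by at most $CN^2b^{-2}\Lambda^{-1}\|\Psi\|\|\nabla\Psi\|$. We use the Gibbs state of each model as a trial state for the other. By Lemma~\ref{lem:apriori}(i) the pressures differ by at most $CL^Cb^{-2}\Lambda^{-1}$. This is at most $Cb$ if $K$ is large.
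\end{proof}

\section{Proof of \eqref{eq:c2} and Corollary~\ref{cor:mass}}\label{sec:coeff}
\subsection{The first coefficients}
Fix $(T,\mu)\in\cP$ with $T>0$, and repeat the proof of Theorem~\ref{thm:main} with $T_0=T$. Then $\nu=0$ and $z=1$. The coefficient $c_k$ is the limit, as $b\to0$, of the $k$-th Taylor coefficient of $P(1,g)$ in $\delta$, where by \eqref{eq:zg}
\begin{equation}\label{eq:gdelta}
g=4\pi\delta+4\pi\big(|\log b|+\tfrac14\big)\delta^2+\dots .
\end{equation}
The graphs with one and two vertices give, as $b\to0$,
$$
P(1,g)=c_0-\big(\varrho^2+O(b)\big)g+\big(\varrho^2\partial_\mu\varrho+S_b+o(1)\big)g^2+\dots .
$$
The term $\varrho^2\partial_\mu\varrho$ comes from the graphs in which two lines join the vertices. Those with four joining lines give, with $q'=k+k'-q$,
$$
S_b=\pv\!\int\frac{n_kn_{k'}(1-n_q)(1-n_{q'})}{q^2+q'^2-k^2-k'^2}\Big(2\hat u_b(q-k)^2-\hat u_b(q-k)\hat u_b(q-k')\Big)\frac{\dd k\,\dd k'\,\dd q}{(2\pi)^6}.
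$$
We have dropped the factors $\hat\eta$. This changes $S_b$ by $o(1)$, because $\Lambda\ge b^{-2}$ and $|\hat u_b(q)|\lesssim(1+b|q|)^{-3/2}$.

Expand the numerator. The term with four factors $n$ is odd under $(k,k')\leftrightarrow(q,q')$ and vanishes. In the two terms with three factors we may replace $\hat u_b$ by $1$ in the limit. The denominator equals $2(q-k)\cdot(q-k')$, so these terms produce the last line of \eqref{eq:c2}.

In the term with two factors put $h=(k-k')/2$ and $l=(q-q')/2$. The kernel of $\pv(-\Delta-h^2)^{-1}$ is $-\frac14Y_0(|h||x|)$, with $Y_0(s)=\frac2\pi\log(e^{\gamma_{\rm E}}s/2)+o(1)$ as $s\to0$. The mean of $\log|x-y|$ over two points of the unit disc is $-\frac14$. Hence
$$
\pv\!\int\frac{\hat u_b(l-h)\hat u_b(l\pm h)}{2(l^2-h^2)}\frac{\dd l}{(2\pi)^2}=\frac1{4\pi}\Big(|\log b|+\frac14-\log\frac{e^{\gamma_{\rm E}}|h|}2\Big)+o(1),
$$
and the error remains $o(1)$ after integration against $n_kn_{k'}$. When we insert \eqref{eq:gdelta}, the terms $|\log b|+\frac14$ cancel. This gives $c_1=-4\pi\varrho^2$ and \eqref{eq:c2}, and completes the proof of Theorem~\ref{thm:main}.

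\subsection{Low temperatures}
Let $\mu=1$. Then $n_k$ is the probability that $m>k^2$, where $m$ is a logistic random variable with mean $1$ and variance $s^2=\pi^2T^2/3$. Up to errors $O(e^{-1/2T})$ we have
\begin{equation}\label{eq:c01}
c_0=\frac{1+s^2}{4\pi},\qquad\varrho=\partial_\mu\varrho=\frac1{4\pi}.
\end{equation}
In \eqref{eq:c2} we replace $n_k,n_{k'},n_q$ by the indicator functions of discs with squared radii $m_1,m_2,m_3$, and average over independent copies $m_i$ of $m$. Let $d=\max_i|m_i-1|$. The event $d>\frac12$ gives an exponentially small contribution, so we assume $d\le\frac12$.

For $m_1\ge m_2$, Newton's theorem shows that the integral of $\log|k-k'|$ over the two discs is
$$
\pi^2\Big(\frac{m_1m_2}2(\log m_1-1)+\frac{m_2^2}4\Big)=\frac{\pi^2}4\Big(-1+(m_1-1)^2+(m_2-1)^2\Big)+O(d^3).
$$
The right side is symmetric, and its average is $\frac{\pi^2}4(-1+2s^2)+O(T^3)$.

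In the last integral of \eqref{eq:c2} we use polar coordinates around $q$ for $k$ and $k'$, with angles measured from the direction of $q$. The integral over $k$ and $k'$ becomes $\langle\ell_1,\mathcal K\ell_2\rangle$. Here $\ell_i(\theta)$ is the length of the part of the ray in direction $\theta$ that lies in the $i$-th disc, and $\mathcal K$ has the kernel $\pv1/\cos(\theta-\theta')$. As a combination of translates of the Hilbert transform, $\mathcal K$ is bounded on $L^2$ of the circle. It annihilates $\pi$-periodic functions, and $\mathcal K\cos=2\pi\cos$.

Put $\epsilon_i=(q^2-m_i)_+$. The part of $\ell_i$ that is odd under $\theta\mapsto\theta+\pi$ is
$$
-\operatorname{sgn}(\cos\theta)\big(q^2\cos^2\theta-\epsilon_i\big)_+^{1/2}=:-|q|\cos\theta+\varsigma_i(\theta).
$$
We have $|\varsigma_i|\le\min\{\sqrt{\epsilon_i},\epsilon_i/|q\cos\theta|\}$, and so $\|\varsigma_i\|_2\lesssim\epsilon_i^{3/4}$. Newton's theorem gives $\langle-|q|\cos,\mathcal K\ell_i\rangle=2\pi^2(q^2-\epsilon_i)$. Hence
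$$
\langle\ell_1,\mathcal K\ell_2\rangle=2\pi^2(q^2-\epsilon_1-\epsilon_2)+O\big((\epsilon_1\epsilon_2)^{3/4}\big).
$$
The integral of this over $q^2<m_3$ is
$$\pi^3\big(m_3^2-(m_3-m_1)_+^2-(m_3-m_2)_+^2\big)+O(d^{5/2}),$$
with average $\pi^3(1-s^2)+O(T^{5/2})$. Inserting the two averages and \eqref{eq:c01} into \eqref{eq:c2} gives \eqref{eq:c2low}.

\begin{proof}[Proof of Corollary~\ref{cor:mass}]
We scale to $\mu=1$ and put $\Delta_k=c_k(T,1)-c_k(0,1)$. By \eqref{eq:LipT} and Theorem~\ref{thm:main} for hard discs, the polynomial $\sum_{k\le n}\Delta_ky^k$ is bounded by $C_nT$ for $0<y\le T^{1/(n+1)}$ and small $T$. Hence $|\Delta_k|\le C_nT^{1-k/(n+1)}$. Since $n$ is arbitrary, $|\Delta_k|\le C_{k,\vep}T^{1-\vep}$. In particular the $c_k$ are continuous at $T=0$, and \eqref{eq:c01} and \eqref{eq:c2low} hold there too. Theorem~\ref{thm:main} with $n=4$ now gives
$$
p_v(T,1)-p_v(0,1)=\frac{\pi T^2}{12}\Big(1+\frac{\delta^2}2\Big)+O\big(e^{-1/2T}+\delta^2T^{5/2}+\delta^3T^{1-\vep}+\delta^5\big).
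$$
For $\delta^{1-\vep}\le T\le\delta^\vep$ the error is $o(\delta^2T^2)$.
\end{proof}

\end{document}
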